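\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem*{mainlemma}{Main Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\mbar}{{\overline{M}}}
\newcommand{\p}{\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\rspin}{\text{$r$-spin}}
\newcommand{\on}{\operatorname}

\title[Nilpotence on curves with rational tails]
{Witten's conjecture, Virasoro conjecture, and nilpotence on curves with
rational tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof, in every genus, of two known theorems:
\begin{enumerate}
\item Witten's conjecture for $r$-spin curves.
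\item The Virasoro conjecture for projective manifolds with semisimple quantum
cohomology.
\end{enumerate}
Both follow from Givental's work once the geometric potentials are identified
with his formula. Our contribution is a new proof of this identification. It
uses neither the explicit equations of low genus nor the stable cohomology of
mapping class groups. Their place is taken by a nilpotence property of the
difference of two sections of a family of curves.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\subsection{The Witten--Kontsevich theorem}

Let $\tau^{pt}$ be the exponential generating function of the integrals of
cotangent classes over the moduli spaces $\mbar_{g,n}$. Witten \cite{W1}
predicted, and Kontsevich \cite{Ko} proved, that $\tau^{pt}$ is a
$\tau$-function of the KdV hierarchy. Equivalently, it is annihilated by certain
differential operators $L_m$, $m\ge -1$, with $[L_m,L_n]=(m-n)L_{m+n}$. Each of
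the two formulations has a generalization.

\subsection{Spin curves and Gelfand--Dickey hierarchies}

Inserting Witten's $r$-spin class into the integrals gives a series
$\tau^{\rspin}$. \emph{Witten's conjecture} \cite{W2} says that, after a standard
rescaling of the variables, it is the $\tau$-function of the $r$-KdV hierarchy
which satisfies the string equation. Genus zero is treated in \cite{JKV}, and
Y.-P.~Lee \cite{Lee} reached genus two. Faber, Shadrin and Zvonkine \cite{FSZ}
proved the conjecture in all genera, using relations that come from double
ramification cycles to reduce $r$-spin integrals to genus zero.

\subsection{Virasoro constraints}

Let $\tau^X$ be the total descendent Gromov--Witten potential of a smooth
projective variety $X$. Eguchi, Hori and Xiong \cite{EHX}, with a modification by
Katz, attached operators $L_m^X$ to $X$. The \emph{Virasoro conjecture} says that
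$L^X_m\tau^X=0$ for $m\ge-1$. Liu and Tian \cite{LT} proved it in genus zero. For
semisimple quantum cohomology, genus one is due to Dubrovin and Zhang \cite{DZ2},
genus two to Lee \cite{Lee} and Liu \cite{Liu2}, and the general case to Teleman
\cite{Te}.

Teleman's classification of semisimple field theories gives both conjectures at
once. It passes to the limit of large genus, where it relies on Harer stability
and on the Madsen--Weiss theorem, and then patches classes across the boundary
strata. A recent preprint of Liu and Wang \cite{LW} proposes a proof of the
Virasoro conjecture for every $X$ by a long trace computation on derived moduli
stacks. Its authors state that they have not yet verified it, and we make no use
of it.

\subsection{Main results}

\begin{main}
Witten's conjecture holds for every $r\ge2$, and the Virasoro conjecture holds
for every smooth projective variety with generically semisimple quantum
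cohomology. Both hold in all genera.
\end{main}

The part of genus at most two is the main theorem of \cite{Lee}. As in
\cite{Lee, FSZ, Te}, we start from Givental's formula, which builds a potential
out of genus zero data and is known to satisfy the two conjectures
\cite{AG1, AG2}. The problem is to show that it equals the geometric potential.
This is Theorem~\ref{t:rec} below. Its statement is Teleman's, and we prove it
anew.

Here is the argument. Apply the inverse of Givental's transformation to the
geometric theory. The homogeneity equation of the resulting theory $\Omega$ reads
\[
 \deg\Omega_{g,n}(v_1,\dots,v_n)=-\pi_*\Omega_{g,n+1}(v_1,\dots,v_n,E),
\]
where $E$ is the Euler vector and $\pi$ forgets the last point. We must show that
$\Omega$ has degree zero. Suppose we know that $\Omega$ vanishes whenever two
different primitive idempotents $e_i,e_j$ are inserted. Then $E$ can be replaced
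by a multiple of the unit, the right side is zero because $\pi_*\pi^*=0$, and we
are done.

To get that vanishing, put $e_i$ at $x_1$ and $e_j$ at $x_2$. Add a point $y$
carrying $e_i$, multiply by the divisor $[y=x_1]-[y=x_2]$, and forget $y$. Since
$e_i*e_i=e_i$ and $e_i*e_j=0$, this returns the class we started with. But the
divisor is homologically trivial on each smooth curve. After enough repetitions
the product of the divisors is therefore supported on curves whose components
have smaller genus, and there the class vanishes by induction.

\begin{remark*}
The nilpotence used here is an easy cohomological relative of the theorem of
Voevodsky \cite{Voe} and Voisin \cite{Voi} on external powers of algebraically
trivial cycles. The plan of deriving uniqueness from tautological equations goes
back to \cite{DZ1, Liu1, Lee}. Lemma~\ref{l:gauge} is a version for classes of
Givental's conjugation of $L_0$ (compare \cite[\S8]{Te}), and Lemma~\ref{l:g0} is
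a reconstruction argument in the manner of \cite{KM1}. To our knowledge the new
step is the use of nilpotence to separate the idempotents, in
Lemmas~\ref{l:nil} and~\ref{l:split}.

The proof of Theorem~\ref{t:rec} quotes four standard facts: Givental's graph sum
is a group action, boundary divisors generate $H^*(\mbar_{0,n})$, the Leray
filtration is multiplicative, and Deligne's description of the classes supported
on a subvariety. We do not reprove Teleman's classification of inhomogeneous
theories, which the two conjectures do not need.
\end{remark*}

\section{Review of the geometric theories}

\subsection{Cohomological field theories}

Let $K$ be an algebraically closed field of characteristic zero, and let $H$ be
a finite dimensional $K$-vector space with a nondegenerate symmetric form
$(\cdot,\cdot)$. Adjoints are denoted by an asterisk. We identify $a\otimes b$
with the operator $v\mapsto(b,v)a$, so that the inverse of the form becomes the
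identity operator.

\begin{definition*}[\cite{KM1}]
A \emph{cohomological field theory} (CohFT) is a system of $S_n$-equivariant
linear maps
\[
 \Omega_{g,n}\colon H^{\otimes n}\to H^{\mathrm{even}}(\mbar_{g,n},K),
 \qquad 2g-2+n>0,
\]
which satisfies the \emph{splitting axiom}: the pull-back of $\Omega_{g,n}$ by a
gluing map is obtained by placing $\Omega$ on each factor and the inverse of the
form at the node. A \emph{unit} is a vector $\1$ with
\[
 \Omega_{g,n+1}(v_1,\dots,v_n,\1)=\pi^*\Omega_{g,n}(v_1,\dots,v_n),\qquad
 \Omega_{0,3}(a,b,\1)=(a,b).
\]
\end{definition*}

The rule $(a*b,c)=\Omega_{0,3}(a,b,c)$ defines a commutative associative product.
The degree zero part $\omega$ of $\Omega$ is a CohFT determined by this product
and the form. For instance,
$\omega_{0,n}(v_1,\dots,v_n)=(v_1*\dots*v_{n-1},v_n)$.

We use three operations on equivariant systems of classes. The operator $\deg$
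multiplies $H^{2k}$ by $k$. For $\mu\in\on{End}H$ and $f\in H[[z]]$, put
\begin{align*}
 (\mu\cdot\Omega)_{g,n}(v_1,\dots,v_n)
   &=\sum_k\Omega_{g,n}(v_1,\dots,\mu v_k,\dots,v_n),\\
 (P_f\Omega)_{g,n}(v_1,\dots,v_n)
   &=\pi_*\Omega_{g,n+1}(v_1,\dots,v_n,f).
\end{align*}
Here and below, a series in $z$ inserted at the $k$-th point is evaluated at the
cotangent class $\psi_k$.

The sections $\sigma_k$ of $\pi$ are disjoint, $\sigma_k^*\psi_{n+1}=0$, and
$\psi_k^l=\pi^*\psi_k^l+\sigma_{k*}\psi_k^{l-1}$ for $l\ge1$. It follows that the
operators $P_f$ with $f(0)=0$ commute, and that a product of them is computed by
inserting all the series and forgetting all the new points at once. It also
follows that, for a CohFT $\Omega$ and $a_1,\dots,a_n,f\in H[[z]]$,
\begin{multline}\label{e:comp}
 \pi_*\Omega_{g,n+1}(a_1,\dots,a_n,f)=(P_f\Omega)_{g,n}(a_1,\dots,a_n)\\
 +\sum_k\Omega_{g,n}\Big(a_1,\dots,f(0)*\frac{a_k-a_k(0)}{z},\dots,a_n\Big).
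\end{multline}

\subsection{Homogeneity}

Let $E\in H$, and let $\mu\in\on{End}H$ satisfy $\mu^*=-\mu$ and
$\mu\1=-\frac d2\1$ for a scalar $d$. A CohFT with unit is \emph{homogeneous} if
\[
 (\deg\Omega+P_E\Omega)_{g,n}
 =(\mu\cdot\Omega)_{g,n}+\tfrac d2(2g-2+n)\,\Omega_{g,n}.
\]
Since $\pi_*\psi_{n+1}=2g-2+n$, this can be written
\begin{equation}\label{e:hom}
 (\deg+P_E)\Omega=\mu\cdot\Omega-P_{z\mu\1}\Omega .
\end{equation}

Let $U$ be the self-adjoint operator $E*$. We will assume that \emph{$U$ has
distinct eigenvalues} $u_i$. Then $E$ generates the algebra $H$, and there is an
orthogonal basis $\{e_i\}$ with
\[
 e_i*e_j=\delta_{ij}e_i,\qquad \1=\sum e_i,\qquad E=\sum u_ie_i .
\]

\subsection{The two examples}\label{s:ex}

In both examples $H$ has a basis $\{\phi_a\}$ with degrees $d_a$, and
$\mu\phi_a=(d_a-\frac d2)\phi_a$. One is given a CohFT with unit $\Omega^0$, and
its shift to the point $s=\sum s^a\phi_a$ of the Frobenius manifold is the CohFT
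with unit $\Omega^s=\exp(P_s)\Omega^0$.

\emph{Gromov--Witten theory.} Let $\Lambda$ be the complex Novikov ring of $X$,
with curve classes taken modulo torsion. Let the $s^a$ be formal variables, and
let $K$ be an algebraic closure of the fraction field of $\Lambda[[s]]$. Generic
semisimplicity means that the quantum product at $s$ is semisimple over $K$. No
convergence is assumed. All cohomology of $X$ is then of type $(p,p)$ \cite{HMT},
so the Hodge grading is half the usual one. Take $H=H^*(X,K)$,
$\phi_a\in H^{2d_a}(X)$ and $d=\dim X$, and let $\Omega^0$ be given by the
Gromov--Witten classes \cite{KM1, Be}.

The term of $\Omega^s_{g,n}(\phi_{a_1},\dots,\phi_{a_n})$ with curve class
$\beta$ and monomial $s^{b_1}\cdots s^{b_m}$ has complex degree
\[
 (g-1)d+\sum_k d_{a_k}-\int_\beta c_1(X)-\sum_l(1-d_{b_l}).
\]
By the divisor axiom, $\Omega^s$ is therefore homogeneous with
$E=c_1(X)+\sum(1-d_a)s^a\phi_a$.

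\emph{Spin curves.} Take $K=\cc$, $0\le a\le r-2$,
$(\phi_a,\phi_b)=\delta_{a+b,r-2}$, $d_a=a/r$ and $d=(r-2)/r$. Witten's classes
form a CohFT with unit $\Omega^0$ of pure degree $(g-1)d+\sum d_{a_k}$
\cite{PV, Po}. The shift $\Omega^s$ is polynomial in $s$, and the same count
shows that it is homogeneous with $E=\sum(1-d_a)s^a\phi_a$. Its Frobenius
manifold is that of the $A_{r-1}$ singularity, which is generically semisimple;
see \cite{JKV} and \cite[\S1]{PPZ}.

On a semisimple conformal Frobenius manifold the eigenvalues of $U$ are canonical
coordinates \cite{Du}: the derivative of $u_j$ along $e_i$ is $\delta_{ij}$. So
in both examples they are distinct at the generic point. For spin curves we fix
a complex point $s$ at which they are distinct.

\section{The loop group and higher genus potentials}

\subsection{The action on classes}\label{s:act}

Consider the group of series $R(z)\in 1+z\on{End}(H)[[z]]$ with
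$R^*(-z)R(z)=1$. It acts on the left on CohFTs with unit \cite[\S2]{PPZ}. We need
the formula for the action of $R^{-1}$. Put
\begin{equation}\label{e:TV}
 T=z(\1-R(z)\1),\qquad \Theta=\exp(P_T)\Omega,\qquad
 V(z,w)=\frac{1-R(z)R^*(w)}{z+w}.
\end{equation}
As $T=O(z^2)$, the operator $P_T$ raises degree, and each $\Theta_{g,n}$ is a
finite sum. The system $\Theta$ is a CohFT, possibly without unit, and
$\Theta_{0,3}=\Omega_{0,3}$. Then
\begin{equation}\label{e:graph}
 (R^{-1}.\Omega)_{g,n}(v_1,\dots,v_n)
 =\sum_\Gamma\frac{1}{|\on{Aut}\Gamma|}\,\xi_{\Gamma*}C_\Gamma .
\end{equation}
The sum is over stable graphs of genus $g$ with $n$ legs, and $\xi_\Gamma$ is the
gluing map. The class $C_\Gamma$ is formed by placing $\Theta$ at every vertex,
$R(z)v_k$ at the $k$-th leg, and $V(z,w)$ at every edge, with $z$ and $w$
evaluated at the cotangent classes of the two branches. The action does not
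change the degree zero part.

The following lemma is standard; see \cite[Proposition 6.7]{AG1}.

\begin{lemma}\label{l:R}
If $U$ has distinct eigenvalues, there is a unique series $R=1+R_1z+\cdots$ with
\begin{equation}\label{e:R}
 zR'+\mu R+\frac{UR-RU}{z}=0 .
\end{equation}
It satisfies $R^*(-z)R(z)=1$.
\end{lemma}

\begin{proof}
The equation says $[R_{k+1},U]=(k+\mu)R_k$ for $k\ge0$. In the basis $\{e_i\}$ it
is solvable exactly when $(k+\mu)R_k$ has zero diagonal, and it then determines
the off-diagonal part of $R_{k+1}$. The skew operator $\mu$ has zero diagonal. So
the condition holds for $k=0$, and for $k>0$ it determines the diagonal of $R_k$
from the other entries. Finally, differentiation shows that $R^*(-z)R(z)$ solves
\eqref{e:R} with $\mu=0$, so it equals $1$ by uniqueness.
\end{proof}

\subsection{Givental's $\tau$-function}

The \emph{ancestor potential} of a CohFT is
\[
 \A(\Omega)=\exp\sum_{g,n}\frac{\hbar^{g-1}}{n!}\int_{\mbar_{g,n}}
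 \Omega_{g,n}(t,\dots,t),\qquad t\in H[z].
\]
A hat denotes the quantization of \cite{AG1}. Let $\tau$ be $\tau^X$ or
$\tau^{\rspin}$, and let $F_1$ be its primary genus one potential. Let
$S_s=1+O(z^{-1})$ be the solution of $z\,\p S/\p s^a=\phi_a*S$ formed from the
two-point descendents of genus zero. The Kontsevich--Manin formula \cite{KM2}, in
the form of \cite[Theorem 5.1]{AG1}, is
\begin{equation}\label{e:KM}
 \tau=e^{F_1(s)}\,\hat S_s^{-1}\A(\Omega^s).
\end{equation}
It is stated there for $X$. For spin curves one has $\tau=\A(\Omega^0)$ and
$S_0=1$. Integrating \eqref{e:comp} with $f=\phi_a$ shows that $\p/\p s^a$ acts
on $e^{F_1(s)}\A(\Omega^s)$ as the quantization of $(\phi_a*)/z$, and
\eqref{e:KM} follows in this case too.

Let $\omega^s$ be the degree zero part of $\Omega^s$, and let $R$ be given by
Lemma~\ref{l:R}.\footnote{This is Givental's $R$-matrix, written in a flat frame.
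The operator $\mu$ enters his differential equations with the opposite sign.} Up
to a nonzero scalar factor, Givental's potential is
\begin{equation}\label{e:tauG}
 \tau_G=\hat S_s^{-1}\A(R.\omega^s).
\end{equation}
This is \cite[Definition 6.8]{AG1}: the series $\A(\omega^s)$ is a product of
rescaled copies of $\tau^{pt}$, and the graph sum is the Feynman expansion of the
formula for $\hat R$ in \cite[Proposition 7.3]{AG1}.

\begin{theorem}[Givental]\label{t:giv}
\mbox{}
\begin{enumerate}
\item[(a)] For the Frobenius manifold of $X$, one has $L_m^X\tau_G=0$ for all
$m\ge-1$ \cite[Proposition 7.7 and Theorem 8.1]{AG1}.
\item[(b)] For the Frobenius manifold of $A_{r-1}$, the standard rescaling of
variables makes $\tau_G$ a $\tau$-function of the $r$-KdV hierarchy
\cite[Theorem 1]{AG2}.
\end{enumerate}
\end{theorem}

These are statements about the explicit series \eqref{e:tauG}, deduced from
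Kontsevich's theorem. They do not involve the higher genus invariants of $X$ or
of spin curves.

\begin{remark*}
We recall why (a) is algebraic and so applies at the formal point $s$. Put
\[
 \ell_m(\mu,U)=z^{-1}\big(z^2\p_z+\tfrac z2+z\mu+U\big)^{m+1}.
\]
Up to sign and an additive constant, $L_m^X$ is the quantization of
$\ell_m(\mu,c_1(X)\cup)$. The series $S_s$ conjugates this operator to
$\ell_m(\mu,U)$, and by \eqref{e:R} the series $R$ conjugates the latter to
$\ell_m(0,U)$. On each line $Ke_i$ this is a linear combination of the operators
$\ell_k(0,0)$ of a point. Quantization respects conjugation up to constants, so
$\tau_G$ is an eigenvector of every $L^X_m$. The commutation relations force the
eigenvalues to be zero.
\end{remark*}

\subsection{Reduction to a uniqueness statement}

\begin{theorem}\label{t:rec}
Let $\Omega$ be a homogeneous CohFT with unit for which $U$ has distinct
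eigenvalues. Then $\Omega=R.\omega$, where $\omega$ is the degree zero part of
$\Omega$ and $R$ is the solution of \eqref{e:R}.
\end{theorem}

\begin{proof}[Proof of the Main Theorem from Theorem~\ref{t:rec}]
By Section~\ref{s:ex} the theorem applies to $\Omega^s$ in both examples. By
\eqref{e:KM} and \eqref{e:tauG}, $\tau$ is then a scalar multiple of $\tau_G$,
and Theorem~\ref{t:giv} applies to it. The string equation for $\tau^{\rspin}$
follows from \eqref{e:comp} with $f=\1$.
\end{proof}

Theorem~\ref{t:rec} is a consequence of the next two statements.

\begin{lemma}\label{l:gauge}
Under the hypotheses of Theorem~\ref{t:rec}, $(\deg+P_E)(R^{-1}.\Omega)=0$.
\end{lemma}

\begin{mainlemma}
Let $\Omega$ be a CohFT with unit, and let $E$ be a vector such that $E*$ has
distinct eigenvalues. If $(\deg+P_E)\Omega=0$, then $\Omega$ has degree zero.
\end{mainlemma}

Indeed, together they show that $R^{-1}.\Omega$ equals its degree zero part,
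which is $\omega$. They are proved in Sections~\ref{s:gauge} and~\ref{s:taut}
respectively.

\section{Transformation of the homogeneity equation}\label{s:gauge}

We apply $\deg+P_E$ to the sum \eqref{e:graph}, keeping the notation
\eqref{e:TV}.

\subsection{Vertices}

We have
\begin{align*}
 \deg\Theta&=\exp(P_T)\deg\Omega+P_{zT'-T}\Theta,\\
 P_E\Theta&=\exp(P_T)P_E\Omega+P_{UT/z}\Theta,\\
 \exp(P_T)(\mu\cdot\Omega)&=\mu\cdot\Theta+P_{\mu T}\Theta .
\end{align*}
The first line holds because $P_{z^lv}$ raises degree by $l-1$. For the second,
forget the point carrying $E$ before those carrying $T$, and use \eqref{e:comp}.
In the third, $\mu$ acts either on an original insertion or on a copy of $T$.
Combining them with \eqref{e:hom} gives
$(\deg+P_E)\Theta=\mu\cdot\Theta+P_h\Theta$, where by \eqref{e:R}
\begin{align*}
 h&=zT'-T+UT/z+\mu T-z\mu\1\\
  &=E-(z^2R'+UR+z\mu R)\1=E-RE .
\end{align*}
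Thus $(\deg+P_{RE})\Theta=\mu\cdot\Theta$. By \eqref{e:comp}, for any series
$a_1,\dots,a_n$,
\begin{multline}\label{e:vertex}
 \deg\big(\Theta_{g,n}(a_1,\dots,a_n)\big)
 +\pi_*\Theta_{g,n+1}(a_1,\dots,a_n,RE)\\
 =\sum_k\Theta_{g,n}(a_1,\dots,\nabla a_k,\dots,a_n),
\end{multline}
where
\[
 \nabla a=za'+\mu a+U\,\frac{a-a(0)}{z}.
\]

\subsection{Legs and edges}

A stable graph with $n+1$ legs is obtained from a stable graph $\Gamma$ with $n$
legs in one of three ways. The last leg is attached to a vertex of $\Gamma$, or
to a new trivalent vertex of genus zero placed on a leg, or to such a vertex
placed on an edge. This correspondence respects the weights $1/|\on{Aut}|$.

In $P_E(R^{-1}.\Omega)$, graphs of the first kind supply the second term of
\eqref{e:vertex} at each vertex of $\Gamma$. At a new trivalent vertex the
cotangent classes vanish, and the vertex acts as the operator $U$. Finally,
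$\xi_{\Gamma*}$ raises degree by one for each edge. Hence
$(\deg+P_E)(R^{-1}.\Omega)$ is obtained from \eqref{e:graph} by changing the
factor at a single leg or edge, in all possible ways, as follows.

At a leg, $Rv$ is replaced by
\[
 \nabla(Rv)+V(z,0)Uv
 =\Big(zR'+\mu R+U\frac{R-1}{z}+\frac{1-R}{z}U\Big)v,
\]
which is zero by \eqref{e:R}.

At an edge, $V$ is replaced by
$V+(\nabla\otimes1+1\otimes\nabla)V+V(z,0)UV(0,w)$. This equals $V_1+V_2$, where
\begin{align*}
 V_1&=(1+z\p_z+w\p_w)V+\mu V+V\mu^*,\\
 V_2&=U\,\frac{V-V(0,w)}{z}+\frac{V-V(z,0)}{w}\,U+V(z,0)\,U\,V(0,w).
\end{align*}
Write $A=R(z)$ and $B=R^*(w)$, so that $(z+w)V=1-AB$. From $\mu+\mu^*=0$ and
\eqref{e:R} we get
\begin{align*}
 (z+w)V_1&=-(zA'+\mu A)B-A(wB'+B\mu^*)\\
  &=\frac{(UA-AU)B}{z}+\frac{A(BU-UB)}{w}.
\end{align*}
Substituting $V(z,0)=(1-A)/z$ and $V(0,w)=(1-B)/w$ gives
\[
 V_2=\frac{UV}{z}+\frac{VU}{w}+\frac{AUB-U}{zw},
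\]
and therefore
\[
 (z+w)V_2=\frac{(AU-UA)B}{z}+\frac{A(UB-BU)}{w}.
\]
So $V_1+V_2=0$. This proves Lemma~\ref{l:gauge}. \qed

\section{Tautological equations and the Main Lemma}\label{s:taut}

Throughout this section $\Omega$ and $E$ are as in the Main Lemma.

\subsection{Genus zero}

\begin{lemma}\label{l:g0}
Every $\Omega_{0,n}$ has degree zero.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=3$ being trivial. Let $n\ge4$. The positive
degree part of $\Omega_{0,n}$ restricts to zero on every boundary divisor. These
divisors generate the ring $H^*(\mbar_{0,n})$ \cite{Ke}, so by Poincar\'e duality
that part lies in top degree. It remains to show that the symmetric $n$-linear
form $c=\int\Omega_{0,n}$ vanishes.

The unit axiom gives $c(\1,\dots)=0$. The equation
$(P_E\Omega)_{0,n-1}=-\deg\Omega_{0,n-1}=0$ gives $c(E,\dots)=0$. Now integrate
$\Omega_{0,n+1}(E,a,b,y,\dots)$ over the two sides of the WDVV relation
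$(12|34)=(13|24)$. By induction, only divisors of the form
$\mbar_{0,3}\times\mbar_{0,n}$ contribute, and we obtain
\begin{multline*}
 c(E*a,b,y,\dots)+c(E,a,b*y,\dots)\\
 =c(E*b,a,y,\dots)+c(E,b,a*y,\dots).
\end{multline*}
For $a=e_i$ and $b=e_j$ this reads $(u_i-u_j)\,c(e_i,e_j,\dots)=0$. So
$c(e_i,e_j,\dots)=0$ for $i\ne j$, and then
$c(e_i,e_i,\dots,e_i)=c(\1,e_i,\dots,e_i)=0$.
\end{proof}

\subsection{An equation on curves with rational tails}

Let $g\ge1$. For a set $J$ of at least two markings, let $D_J$ be the boundary
divisor in $\mbar_{g,N}$ whose general curve has a component of genus zero
carrying exactly the markings in $J$. Every other boundary divisor is the image
of a gluing map all of whose factors have genus less than $g$. We call these the
gluing maps \emph{of lower genus}. The complement of their images is the space
$M^{\rt}_{g,N}$ of curves with rational tails, that is, of stable curves having
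a smooth component of genus $g$. Put
\[
 \Delta_{jk}=\sum_{J\supset\{j,k\}}D_J .
\]
This class is the pull-back of $D_{\{j,k\}}$ under the map that forgets all
markings but $j$ and $k$. In particular it is compatible with pull-back under
forgetting any other marking. Fix $n\ge2$, and define
\[
 Z_m=\prod_{k=n+1}^{n+m}(\Delta_{1k}-\Delta_{2k})\in H^{2m}(\mbar_{g,n+m}).
\]

\begin{lemma}\label{l:nil}
For $m>6g-2$, the class $Z_m$ vanishes on $M^{\rt}_{g,n+m}$. Consequently
$Z_m=\sum_\xi\xi_*\alpha_\xi$ for some cohomology classes $\alpha_\xi$, where
$\xi$ runs over the gluing maps of lower genus.
\end{lemma}

\begin{proof}
We use rational coefficients, so cohomology may be computed on coarse spaces.
Consider the proper forgetful map
\[
 f\colon M^{\rt}_{g,n+m}\to M^{\rt}_{g,2}
\]
and its Leray filtration $F^0\supset F^1\supset\cdots$ on
$H^*(M^{\rt}_{g,n+m})$. It satisfies $F^a\cdot F^b\subset F^{a+b}$. By proper
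base change, $F^1$ consists of the classes that vanish on every fibre. The base
has real dimension $6g-2$, so $F^m=0$.

Keeping only the markings $1,2,k$ maps $M^{\rt}_{g,n+m}$ to the universal curve
over $M^{\rt}_{g,2}$. The class $\Delta_{1k}-\Delta_{2k}$ is the pull-back of the
difference of the two sections. A curve $(C,x_1,x_2)$ in $M^{\rt}_{g,2}$ is
either smooth or has a single rational tail containing both points. In either
case $x_1$ and $x_2$ lie on the same component, so $[x_1]-[x_2]=0$ in $H^2(C)$.
Thus each of the $m$ factors of $Z_m$ lies in $F^1$, and their product vanishes
on $M^{\rt}_{g,n+m}$.

The second assertion follows from \cite[Corollaire 8.2.8]{De}: if $M$ and
$\tilde Y$ are smooth and proper and $\xi\colon\tilde Y\to M$ has image $Y$, then
the kernel of $H^*(M)\to H^*(M\setminus Y)$ is the image of $\xi_*$. To apply
this to the stack $\mbar_{g,n+m}$, pull back along a generically finite
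surjection from a smooth projective variety, resolve its fibre products with the
gluing maps, and push forward again.
\end{proof}

We will need no information about the classes $\alpha_\xi$.

\subsection{Separation of the idempotents}

Call a class $\Omega_{g,n}(e_{i_1},\dots,e_{i_n})$ \emph{mixed} if the indices
$i_1,\dots,i_n$ are not all equal.

\begin{lemma}\label{l:split}
All mixed classes vanish.
\end{lemma}

\begin{proof}
We use induction on $g$. In genus zero the claim follows from Lemma~\ref{l:g0},
because a product of distinct $e_i$ is zero. Let $g\ge1$. We first check that,
for $j\le N$,
\begin{equation}\label{e:mult}
 \pi_*\big(\Delta_{j,N+1}\,\Omega_{g,N+1}(v_1,\dots,v_N,b)\big)
 =\Omega_{g,N}(v_1,\dots,b*v_j,\dots,v_N).
\end{equation}
The summand $D_{\{j,N+1\}}$ of $\Delta_{j,N+1}$ is the section $\sigma_j$, and it
contributes the right side. Any other summand $D_J$ has $|J|\ge3$. By
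Lemma~\ref{l:g0} and the splitting axiom, the restriction of $\Omega_{g,N+1}$ to
$D_J$ is pulled back from the factor of genus $g$. On $D_J$ the map $\pi$ forgets
a point of the factor of genus zero and has fibres of dimension one. So $D_J$
contributes zero, which proves \eqref{e:mult}.

Now take a mixed class of genus $g$, ordered so that $i_1\ne i_2$. Put
$e=e_{i_1}$ and
\[
 \gamma_m=\Omega_{g,n+m}(e_{i_1},\dots,e_{i_n},e,\dots,e),\qquad m\ge0.
\]
Since $e*e_{i_1}=e_{i_1}$ and $e*e_{i_2}=0$, formula \eqref{e:mult} and the
projection formula give $\pi_*(Z_m\gamma_m)=Z_{m-1}\gamma_{m-1}$. Hence, for
every $m$, the class $\gamma_0$ is the push-forward of $Z_m\gamma_m$.

On the other hand, $\xi^*\gamma_m=0$ for every gluing map $\xi$ of lower genus.
Indeed, the splitting axiom inserts $\sum_i e_i\otimes e_i/(e_i,e_i)$ at the
node. If the node is nonseparating, every term is a mixed class of genus $g-1$.
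If it is separating, then in the $i$-th term one of $i_1,i_2$ differs from $i$,
and the factor carrying that marking is a mixed class of genus less than $g$.
All these classes vanish by induction. For $m>6g-2$, Lemma~\ref{l:nil} now gives
\[
 Z_m\gamma_m=\sum_\xi\xi_*(\alpha_\xi\cdot\xi^*\gamma_m)=0 .
\]
Therefore $\gamma_0=0$.
\end{proof}

\subsection{Proof of the Main Lemma}

Let $n\ge1$. The vector $E-u_{i_1}\1$ is a linear combination of the $e_j$ with
$j\ne i_1$. By Lemma~\ref{l:split} and the unit axiom,
\[
 \Omega_{g,n+1}(e_{i_1},\dots,e_{i_n},E)
 =u_{i_1}\,\pi^*\Omega_{g,n}(e_{i_1},\dots,e_{i_n}).
\]
Since $\pi_*\pi^*=0$, we get $\deg\Omega_{g,n}=-(P_E\Omega)_{g,n}=0$. The case
$n=0$ follows because $\pi^*\Omega_{g,0}=\Omega_{g,1}(\1)$ and $\pi^*$ is
injective. This proves the Main Lemma, and with it Theorem~\ref{t:rec} and the
Main Theorem. \qed

\end{document}
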